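\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\gd}{gd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\cone}{cone}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\calo}{\mathcal{O}}
\newcommand{\calg}{\mathcal{G}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\makeatletter\let\c@equation=\c@theorem\makeatother
\renewcommand{\theequation}{\thetheorem}

\title[On the Eilenberg--Ganea problem and Bestvina's examples]
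{On the Eilenberg--Ganea problem, Bestvina's examples and two-dimensional
models for subgroups of Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bestvina proposed the torsionfree subgroups of finite index in certain Coxeter
groups as finitely presented counterexamples to the Eilenberg--Ganea
Conjecture. The nerves of these Coxeter groups are acyclic, two-dimensional
and not simply connected. We show that for the standard example, where the
nerve is a spine of the Poincar\'e homology sphere, every torsionfree subgroup
has geometric dimension at most two. For an arbitrary Coxeter group with
two-dimensional nerve and virtual cohomological dimension two, we show that
every sufficiently deep subgroup of finite index has a finite two-dimensional
classifying space.
\end{abstract}

\maketitle

%======================================================================
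\section{Introduction}\label{sec:intro}

\subsection{Two-dimensional models for classifying spaces}

For a torsionfree group $N$ let $\cd(N)$ be its cohomological dimension and
let $\gd(N)$ be the least dimension of a $CW$-model for $BN$. By theorems of
Eilenberg--Ganea~\cite{EG} and Stallings--Swan these numbers agree, except
possibly when $\cd(N)=2$ and $\gd(N)=3$. The Eilenberg--Ganea Conjecture
asserted that this exception never occurs. A finitely generated counterexample
has recently been announced in~\cite{OpenAI}. We know of no finitely presented
counterexample.

Two families of candidates have been around since the 1990s. The first consists
of the groups of Bestvina and Brady~\cite{BB}, which are not finitely
presented. The second is due to Bestvina~\cite{Bestvina} and consists of groups
having a finite classifying space. This paper is about the second family.

\subsection{Bestvina's examples}

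All Coxeter systems $(W,S)$ in this paper have finite $S$. For $U\subseteq S$
let $W_U$ be the subgroup generated by $U$. The \emph{nerve} $L$ is the
simplicial complex whose simplices are the non-empty subsets $U\subseteq S$
with finite $W_U$. Every finite flag complex $L$ is the nerve of a right-angled
Coxeter group $W_L$.

Let $L$ be a finite acyclic two-dimensional flag complex which is not simply
connected. A torsionfree subgroup $N\subseteq W_L$ of finite index has
$\cd(N)=2$, whereas the model for $BN$ coming from the Davis complex has
dimension three. Bestvina's method for lowering its dimension requires an
embedding of $L$ into a contractible $2$-complex, and in general no such
embedding exists. This leads to the following problem,
see~\cite{Bestvina},~\cite{BLN} and~\cite[Section~8.5]{Davis}.

\begin{problem}[Bestvina's problem]\label{prob:Bestvina}
Do the torsionfree subgroups of finite index in $W_L$ have geometric dimension
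three?
\end{problem}

\begin{example}[The standard example]\label{exa:standard}
Let $P$ be the $2$-skeleton of the Poincar\'e dodecahedral space. It has five
vertices, ten edges and six pentagons. It is acyclic, and $\pi_1(P)$ is the
binary icosahedral subgroup of $SU(2)$. One takes for $L$ any subdivision of
$P$ which is a flag complex, for instance the barycentric one. For suitable
subdivisions $W_L$ is hyperbolic, see~\cite{Dranishnikov}
and~\cite[Section~1]{LP}.
\end{example}

The known results pointed towards a positive answer. Brady, Leary and
Nucinkis~\cite{BLN} proved for certain $L$ that $W_L$ has no two-dimensional
classifying space for proper actions. Leary and
Petrosyan~\cite[Theorem~1.3]{LP} proved more: if $\pi_1(L)$ has a non-trivial
finite-dimensional unitary representation, then $\vcd(W_L)=2$ and there is no
proper contractible two-dimensional $W_L$-$CW$-complex at all. Both arguments
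rely on fixed point sets of finite subgroups, so they leave
Problem~\ref{prob:Bestvina} open.

\subsection{Main results}

We answer Problem~\ref{prob:Bestvina} in the negative. The first theorem
applies to every two-dimensional nerve.

\begin{theorem}[Two-dimensional models after passing to finite index]
\label{the:virtual}
Let $(W,S)$ be a Coxeter system whose nerve $L$ has dimension at most two.
Then the following assertions are equivalent:
\begin{enumerate}
\item\label{the:virtual:vcd} We have $\vcd(W)\le 2$;
\item\label{the:virtual:H} We have $H^2(L;\IZ)=0$;
\item\label{the:virtual:gd} There is a subgroup $N\subseteq W$ of finite index
such that $BN$ has a finite model of dimension at most two.
\end{enumerate}
Suppose that they hold, and let $f$ be the number of triangles of $L$. Then one
can take in~\eqref{the:virtual:gd} any torsionfree normal subgroup $N$ of
finite index such that the image of $W_U$ in $W/N$ has order at least $f/2$ for
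every $U\subseteq S$ with $|U|=4$.
\end{theorem}

Call two triangles of $L$ \emph{neighbours} if they share an edge which lies in
no third triangle of $L$. The classes of the equivalence relation generated by
this are the \emph{sheets} of $L$. If $L$ is a subdivision of a polygonal
complex with $k$ two-cells, then $L$ has at most $k$ sheets.

\begin{theorem}[Nerves with few sheets]\label{the:few_sheets}
Let $(W,S)$ be a Coxeter system whose nerve $L$ satisfies the following
conditions:
\begin{itemize}
\item We have $\dim(L)\le 2$ and $H^2(L;\IZ)=0$;
\item The complex $L$ has at most eight sheets.
\end{itemize}
Then $\gd(N)\le 2$ holds for every torsionfree subgroup $N\subseteq W$. If $N$
has finite index, then $BN$ has a finite model of dimension at most two.
\end{theorem}

Since $P$ has six two-cells, Theorem~\ref{the:few_sheets} together
with~\cite[Theorem~1.3]{LP} gives the following.

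\begin{corollary}[The standard example]\label{cor:standard}
Let $L$ be any flag complex as in Example~\ref{exa:standard}. Then every
torsionfree subgroup of $W_L$ acts freely on a contractible $2$-complex, but
$W_L$ acts properly on no contractible $2$-complex. In particular no subgroup
of $W_L$ is a counterexample to the Eilenberg--Ganea Conjecture.
\end{corollary}

The most commonly used torsionfree subgroup of a right-angled Coxeter group is
its commutator subgroup. For it we can allow any number of sheets, provided
that they are large.

\begin{theorem}[Commutator subgroups]\label{the:commutator}
Let $L$ be a finite two-dimensional flag complex with $H^2(L;\IZ)=0$. Let
$n_1,\ldots,n_k$ be the numbers of vertices of its sheets, and suppose
$\sum_{i=1}^k 2^{-n_i}\le 1$. Then $B[W_L,W_L]$ has a finite model of dimension
at most two.
\end{theorem}

The inequality holds for all sufficiently fine flag subdivisions of a given
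finite $2$-complex.

\begin{remark}[What is not proved]\label{rem:open}
We do not treat nerves of dimension at least three. If the nerve has more than
eight sheets, we cover only those torsionfree subgroups which are contained in
a subgroup to which Theorem~\ref{the:criterion} applies. The Eilenberg--Ganea
Conjecture for finitely presented groups in general is not decided here.
\end{remark}

\subsection{Brown's problem and the method of proof}

Brown~\cite{Brown} asked whether a virtually torsionfree group $\Gamma$ acts
properly on a contractible complex of dimension $\vcd(\Gamma)$.
Corollary~\ref{cor:standard} shows that the negative answer in dimension two
given in~\cite{LP} is caused by the torsion alone.

Our method has some resemblance to L\"uck's work on Brown's
problem~\cite{Lueck}. There one moves to a torsionfree subgroup of finite
index and obtains from the vanishing of a cohomology group a splitting of the
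top differential, see~\cite[Lemma~2.5]{Lueck}. One uses an integral splitting
to change the attaching maps of the top cells, see~\cite[Section~7.2]{Lueck}.
In~\cite[Lemmas~2.4 and~2.5]{Lueck} the splitting is turned into a
$d$-dimensional model by a realization theorem for chain complexes. This
requires $d\ge 3$, and the case $d=2$ is not considered there.

For $d=2$ we realize a similar splitting geometrically, for one cell at a time. Let
$\Sigma$ be the Davis complex. Every vertex of $N\backslash\Sigma$ has link
$L$. Since $H^2(L;\IZ)=0$, any triangle of the link is separated from the other
triangles by a map to the circle. Inserting this circle at the vertex changes
the attaching maps so that one $3$-cell can be cancelled. Each vertex can be
used only once, so we have to count. It turns out that after the removal of a
few $3$-cells all the others collapse, and that their number divided by $[W:N]$
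becomes small when $N$ becomes deep.

Collapses and the trading of cells whose dimensions differ by two go back to
Whitehead, see~\cite{Cohen}. Collapsing along spanning trees of a dual graph is
a standard device in discrete Morse theory~\cite{Forman}. The use of
cohomological properties of the nerve to lower the dimension of $\Sigma$ is due
to Bestvina~\cite{Bestvina}.

Section~\ref{sec:trading} contains the trading construction, and
Section~\ref{sec:dismantling} the combinatorics of the nerve. They are combined
in Section~\ref{sec:criterion}, and the theorems above are deduced in
Section~\ref{sec:proofs}.

%======================================================================
\section{Trading three-cells for loops}\label{sec:trading}

Cells of a $CW$-complex are open cells.

\subsection{Collapses}

\begin{definition}[Regular and free faces]\label{def:faces}
Let $Y$ be a $CW$-complex of dimension at most three. A $2$-cell $a$ is a
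\emph{regular face} of a $3$-cell $c$ if there are a convex $3$-polytope $Q$, a
facet $A$ of $Q$ and a characteristic map $\chi\colon Q\to Y$ for $c$ such that
\begin{itemize}
\item the map $\chi|_A$ is a characteristic map for $a$;
\item the image of $\partial Q\setminus\operatorname{int}(A)$ does not meet $a$.
\end{itemize}
It is a \emph{free face} of $c$ if in addition $a$ meets the closure of no
other $3$-cell.
\end{definition}

If $a$ is a free face of $c$, then $Y\setminus(a\cup c)$ is a subcomplex. It is
a strong deformation retract of $Y$, since $Q$ deformation retracts onto
$\partial Q\setminus\operatorname{int}(A)$. We call the passage to
$Y\setminus(a\cup c)$ a \emph{collapse}.

\begin{lemma}\label{lem:simultaneous}
Consider a family, indexed by a set $J$, of finite sequences of collapses, each
of which starts at $Y$. Let $E_j$ be the union of the cells removed by the
$j$-th sequence. If the $E_j$ are pairwise disjoint, then
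$Y\setminus\bigcup_{j\in J}E_j$ is a strong deformation retract of $Y$.
\end{lemma}

\begin{proof}
Let $j\ne j'$. A $2$-cell of $E_{j'}$ is a free face at some stage of the
sequence $j'$, and the $3$-cells of $E_j$ are all present at that stage. Hence
the closure of $E_j$ does not meet $E_{j'}$. The deformation retraction
belonging to $j$ moves only points of $E_j$ and keeps them in the closure of
$E_j$. So these deformations can be performed simultaneously. The result is
continuous because it is continuous on each closed cell.
\end{proof}

\subsection{Replacing a vertex by a circle}

By a \emph{polyhedral complex} we mean a locally finite regular $CW$-complex
$M$ whose closed cells are identified, compatibly with faces, with simple
convex Euclidean polytopes of finitely many isometry types. Fix a small
$\epsilon>0$, and let $v$ be a vertex. In each closed cell containing $v$, the
points on the edges at distance $\epsilon$ from $v$ span a simplex. These
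simplices form the link $\lk(v)$, which bounds a neighbourhood $\cone(\lk(v))$
of $v$. The neighbourhoods of distinct vertices are disjoint. The triangles of
$\lk(v)$ correspond bijectively to the $3$-cells having $v$ as a vertex.

\begin{proposition}[Trading]\label{pro:trading}
Let $M$ be a polyhedral complex of dimension at most three and let $R$ be a set
of $3$-cells of $M$. Suppose that for every $c\in R$ a vertex $v(c)$ of $c$ is
given such that the following conditions are satisfied:
\begin{itemize}
\item The vertices $v(c)$ for $c\in R$ are pairwise distinct;
\item We have $H^2(\lk(v(c));\IZ)=0$ for every $c\in R$.
\end{itemize}
Then $M$ is homotopy equivalent to a $CW$-complex $Y$ with the following
properties:
\begin{enumerate}
\item\label{pro:trading:cells} The complex $Y$ has one $n$-cell for each
$n$-cell of $M$ which is not in $R$, one further $1$-cell for each $c\in R$,
and no other cells;
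\item\label{pro:trading:faces} Let $a$ be a $2$-cell of $M$ and let $b\notin R$
be a $3$-cell of $M$. If $a$ is a face of $b$ in $M$, then it is a regular face
of $b$ in $Y$. Otherwise $a$ does not meet the closure of $b$ in $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $c\in R$. Put $L_c=\lk(v(c))$ and let $t_c$ be the open triangle of $L_c$
corresponding to $c$. Orient the simplices of $L_c$. As $L_c$ is
two-dimensional and $H^2(L_c;\IZ)$ vanishes, every integral $2$-cochain is a
coboundary. So there is an integral $1$-cochain $\varphi_c$ with
\[
\varphi_c(\partial t_c)=1
\qquad\text{and}\qquad
\varphi_c(\partial t)=0\quad\text{for all triangles } t\ne t_c .
\]
Map the $1$-skeleton of $L_c$ to $S^1$ by sending all vertices to the base
point and each edge $e$ to a loop of degree $\varphi_c(e)$. This map has degree
zero on the boundary of every triangle other than $t_c$. Therefore it extends
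to a map
\[
g_c\colon L_c\setminus t_c\to S^1 .
\]
Let $K_c$ be obtained from $S^1$ by attaching the closed triangle
$\overline{t_c}$ along $g_c|_{\partial t_c}$. This attaching map has degree
one, so $K_c$ is contractible. The map $g_c$ extends to a cellular map
$f_c\colon L_c\to K_c$ whose restriction to $\overline{t_c}$ is the
characteristic map of the only $2$-cell $d_c$ of $K_c$.

Let $M^\circ$ be obtained from $M$ by removing $\cone(L_c)\setminus L_c$ for all
$c\in R$. It is a regular $CW$-complex containing $\coprod_{c\in R}L_c$ as a
subcomplex. Its remaining cells correspond to the cells of $M$ other than the
vertices $v(c)$. Their closures are the original polytopes truncated at those
vertices $v(c)$ which they contain. We have
\[
M=M^\circ\cup_{\coprod L_c}\coprod_{c\in R}\cone(L_c),
\]
and we define
\[
Y'=M^\circ\cup_{\coprod f_c}\coprod_{c\in R}K_c .
\]
Since $K_c$ is contractible, $f_c$ extends to a map $\cone(L_c)\to K_c$, which
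is necessarily a homotopy equivalence. The inclusion
$\coprod_{c\in R} L_c\to M^\circ$ is a cofibration. Hence the gluing lemma
yields a homotopy equivalence $M\to Y'$.

The cells of $Y'$ are the cells of $M^\circ$ outside $\coprod_{c\in R} L_c$,
together with the three cells of each $K_c$. We let the $0$-cell of $K_c$
correspond to $v(c)$. Consider a $3$-cell $b$ of $M$. Its characteristic map in
$Y'$ is defined on the truncated polytope, which has two kinds of facets.
\begin{itemize}
\item There is one facet for each two-dimensional face $a$ of $b$ in $M$. On it
the map is a characteristic map of the cell $a$ of $Y'$.
\item There is one triangle in $L_c$ for each $c\in R$ such that $v(c)$ is a
vertex of $b$. If $b\ne c$, this triangle is different from $t_c$ and is mapped
into the circle of $K_c$. If $b=c$, it is $\overline{t_c}$, and on it the map
is the characteristic map of $d_c$.
\end{itemize}
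It follows that $d_c$ is a free face of $c$ in $Y'$ for every $c\in R$. Let $Y$
be obtained from $Y'$ by removing $c$ and $d_c$ for all $c\in R$. By
Lemma~\ref{lem:simultaneous} it is a deformation retract of $Y'$.
Assertion~\eqref{pro:trading:cells} holds by construction, and
assertion~\eqref{pro:trading:faces} follows from the list of facets above.
\end{proof}

\begin{remark}[The effect on presentations]
The $1$-skeleton of $Y$ is that of $M$ with a loop $y_c$ added at each $v(c)$.
If the boundary word of a $2$-cell passes $v(c)$ through the corner given by
the oriented edge $e$ of $L_c$, then $y_c^{\varphi_c(e)}$ is inserted at this
place. The $3$-cell $c$ is discarded.
\end{remark}

%======================================================================
\section{Dismantling the nerve}\label{sec:dismantling}

In this section $L$ is a finite simplicial complex of dimension at most two.

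\begin{definition}[Patch]
Let $L'\subseteq L$ be a subcomplex. Two triangles are \emph{neighbours in
$L'$} if they lie in $L'$ and share an edge which lies in no third triangle of
$L'$. A \emph{patch} of $L'$ is a non-empty set $T$ of triangles of $L'$ such
that any two elements of $T$ are joined by a sequence of elements of $T$ in
which consecutive terms are neighbours in $L'$.
\end{definition}

A single triangle is always a patch. The sheets of $L$ are its maximal patches.

\begin{definition}[Dismantling]\label{def:dismantling}
A \emph{dismantling} of $L$ is a sequence of subcomplexes
$L=L_0\supseteq L_1\supseteq\cdots\supseteq L_n$ such that $L_n$ is the
$1$-skeleton of $L$, and $L_i$ is obtained from $L_{i-1}$ by deleting a set
$T_i$ of open triangles. Each step is declared to be of one of the following
two kinds:
\begin{itemize}
\item In a \emph{free step}, $T_i$ consists of one triangle, and this triangle
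has an edge lying in no other triangle of $L_{i-1}$;
\item In a \emph{patch step}, $T_i$ is a patch of $L_{i-1}$.
\end{itemize}
We denote by $I\subseteq\{1,\ldots,n\}$ the set of patch steps, and by $U_i$
the set of vertices of the triangles in $T_i$.
\end{definition}

\begin{lemma}\label{lem:dismantlings}
Let $k$ be the number of sheets of $L$.
\begin{enumerate}
\item\label{lem:dismantlings:pairs} If $H^2(L;\IZ)=0$, then $L$ has a
dismantling such that $|T_i|=2$, and hence $|U_i|=4$, holds for every $i\in I$;
\item\label{lem:dismantlings:single} There is a dismantling with $|I|=k$ such
that $|T_i|=1$ holds for every $i\in I$;
\item\label{lem:dismantlings:sheets} There is a dismantling with $k$ steps, all
of them patch steps, such that $T_1,\ldots,T_k$ are the sheets of $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{lem:dismantlings:pairs}
Let $L'\subseteq L$ be a subcomplex with $p\ge 1$ triangles, and let $q$ be the
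number of edges lying in at least one of them. The assumption implies
$H_2(L;\IQ)=0$, so the boundary map $\IQ^p\to\IQ^q$ is injective. It is not
surjective, as a single edge is not a cycle. Hence $p<q$. There are exactly
$3p$ incidences between these edges and triangles, and $3p<3q$. So some edge
lies in exactly one or exactly two triangles of $L'$. In the first case we
perform a free step. In the second case the two triangles form a patch of $L'$,
and we perform a patch step. Starting with $L'=L$, we repeat this until no
triangle is left.

\smallskip\noindent\eqref{lem:dismantlings:single}
Choose one triangle in each sheet and delete these in $k$ patch steps. Then
delete the other triangles of each sheet in the order of their distance from
the chosen one, measured by sequences of neighbours in $L$. When its turn
comes, each of them has a neighbour in $L$ which has already been deleted. The
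common edge lies in no other remaining triangle, so the step is free.

\smallskip\noindent\eqref{lem:dismantlings:sheets}
A sheet of $L$ is a patch of every subcomplex containing it.
\end{proof}

%======================================================================
\section{Cancelling the three-cells in quotients of the Davis complex}
\label{sec:criterion}

In this section $(W,S)$ is a Coxeter system whose nerve $L$ has dimension at
most two, and $N\subseteq W$ is a torsionfree subgroup.

\subsection{Review of the Davis complex}

We use the following facts from~\cite[Chapters~7 and~8]{Davis}. The Davis
complex $\Sigma$ is a contractible polyhedral complex with a cellular
$W$-action. Its cells correspond to the cosets $wW_U$, where $U$ is empty or a
simplex of $L$. The cell $wW_U$ has \emph{type} $U$ and dimension $|U|$, its
vertices are the elements of the coset, and the face relation is inclusion of
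cosets. The group $W$ acts by left multiplication. The link of each vertex is
$L$, where the simplex $U$ in the link of $w$ corresponds to the cell $wW_U$.

If an element of $W$ maps a face of $wW_U$ to a face of $wW_U$, then it lies in
the finite group $wW_Uw^{-1}$. Hence $N$ acts freely on $\Sigma$ and every
closed cell embeds into the quotient.

\begin{notation}\label{not:M}
Put $M=N\backslash\Sigma$, and let $V=N\backslash W$ be its set of vertices,
equipped with the right $W$-action.
\end{notation}

Thus $M$ is a polyhedral complex and a model for $BN$, which is finite if $N$
has finite index. It has the following properties.
\begin{itemize}
\item[(M1)] The link of every vertex of $M$ is $L$.
\item[(M2)] For every $x\in V$ and every simplex $U$ of $L$ there is exactly
one cell $x[U]$ of type $U$ having $x$ as a vertex. Its set of vertices is the
orbit $xW_U$, which has $|W_U|$ elements.
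\item[(M3)] If $e$ is an edge of $L$, then the $3$-cells having the $2$-cell
$x[e]$ as a face are exactly the cells $x[t]$, where $t$ runs through the
triangles of $L$ containing $e$.
\end{itemize}

\subsection{A criterion for the existence of a two-dimensional model}

\begin{theorem}[Cancelling all three-cells]\label{the:criterion}
Consider a dismantling of $L$ and natural numbers $m_i\ge 1$ for $i\in I$.
Suppose that the following conditions are satisfied:
\begin{itemize}
\item We have $H^2(L;\IZ)=0$;
\item For every $i\in I$, each orbit of $W_{U_i}$ on $V$ is finite and has at
least $m_i$ elements;
\item We have $\sum_{i\in I}1/m_i\le 1$.
\end{itemize}
Then $M$ is homotopy equivalent to a $CW$-complex of dimension at most two,
which is finite if $N$ has finite index in $W$.
\end{theorem}

\begin{proof}
\emph{Step 1: Choosing vertices.}
Let $\calo$ be the set of pairs $(i,O)$, where $i\in I$ and $O\subseteq V$ is
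an orbit of $W_{U_i}$. Consider a finite subset $\calo'\subseteq\calo$, and let
$V'$ be the union of the orbits occurring in it. For fixed $i$ the orbits are
disjoint. Therefore
\[
|\calo'|
=\sum_{(i,O)\in\calo'}\;\sum_{x\in O}\frac{1}{|O|}
\le\sum_{x\in V'}\;\sum_{i\in I}\frac{1}{m_i}
\le|V'| .
\]
Hall's Theorem, which holds for arbitrary families of finite
sets~\cite{Hall}, now gives pairwise distinct vertices $v(i,O)\in O$ for
$(i,O)\in\calo$.

\smallskip\noindent\emph{Step 2: Trading.}
Choose a triangle $t_i\in T_i$ for each $i\in I$, and put
\[
c(i,O)=v(i,O)[t_i],\qquad R=\{c(i,O)\mid(i,O)\in\calo\}.
\]
The $3$-cells $c(i,O)$ are pairwise distinct, because the type of $c(i,O)$
determines $i$ and its vertices lie in $O$. By (M1) we can apply
Proposition~\ref{pro:trading} to $R$ and the vertices $v(i,O)$. We obtain a
$CW$-complex $Y$ homotopy equivalent to $M$. Its $2$-cells are those of $M$ and
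its $3$-cells are those of $M$ outside $R$. By
Proposition~\ref{pro:trading}~\eqref{pro:trading:faces}, a $2$-cell is a free
face in a subcomplex of $Y$ as soon as exactly one of the $3$-cells listed for
it in (M3) belongs to this subcomplex.

\smallskip\noindent\emph{Step 3: Collapsing.}
We construct subcomplexes $Y=Y_0\supseteq Y_1\supseteq\cdots\supseteq Y_n$,
each a deformation retract of the previous one, with the following properties:
\begin{itemize}
\item[(a$_i$)] The $3$-cells of $Y_i$ are exactly those $3$-cells of $Y$ whose
type is a triangle of $L_i$;
\item[(b$_i$)] The complex $Y_i$ contains every $2$-cell whose type is an edge
of some triangle of $L_i$.
\end{itemize}
They hold for $i=0$. Suppose that $Y_{i-1}$ has been constructed.

Assume first that step $i$ is free. Write $T_i=\{t\}$, and let $e$ be an edge
of $t$ lying in no other triangle of $L_{i-1}$. For each $3$-cell of type $t$
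choose one of its faces of type $e$. This face belongs to $Y_{i-1}$ by
(b$_{i-1}$), and it is free in $Y_{i-1}$ by (M3) and (a$_{i-1}$). We perform
all these collapses at once by Lemma~\ref{lem:simultaneous} and call the result
$Y_i$. Since $e$ lies in no triangle of $L_i$, both (a$_i$) and (b$_i$) hold.

Assume now that $i\in I$. Call an edge of $L$ \emph{inner} if it lies in
exactly two triangles of $L_{i-1}$ and both belong to $T_i$. Define a graph
$\calg$ as follows. Its nodes are the $3$-cells of $M$ whose type belongs to
$T_i$. Its arcs are the $2$-cells whose type is an inner edge. If the inner
edge $e$ lies in $t$ and $t'$, then the arc $x[e]$ joins $x[t]$ and $x[t']$.

We claim that the components of $\calg$ are the subgraphs $\calg_O$ on the sets
of nodes
\[
\{x[t]\mid x\in O,\ t\in T_i\},
\]
where $O$ runs through the orbits of $W_{U_i}$ on $V$. All vertices of a node
lie in one such orbit, and adjacent nodes have a common vertex. So there is no
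arc between different $\calg_O$. For fixed $x\in V$ the nodes $x[t]$ with
$t\in T_i$ lie in one component, since $T_i$ is a patch of $L_{i-1}$. Every
$s\in U_i$ is a vertex of some $t\in T_i$, and then $x[t]=(xs)[t]$. As $U_i$
generates $W_{U_i}$, the graph $\calg_O$ is connected. This proves the claim.

Each $\calg_O$ is finite, because $O$ is finite. It has exactly one node in
$R$, namely $c(i,O)$. This node is absent from $Y_{i-1}$, while all other nodes
and all arcs of $\calg_O$ are present by (a$_{i-1}$) and (b$_{i-1}$). Choose a
spanning tree of $\calg_O$ with root $c(i,O)$. Run through the other nodes $b$
in the order of their distance from the root in this tree, and let $a(b)$ be
the arc joining $b$ to its parent. The $2$-cells $a(b)$ are pairwise distinct.
By (M3) and (a$_{i-1}$), no $3$-cell of $Y_{i-1}$ other than $b$ and its parent
has $a(b)$ as a face. When we reach $b$, its parent is no longer present. Hence
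$a(b)$ is a free face of $b$ at this moment, and we collapse.

For each $O$ this is a finite sequence of collapses starting at $Y_{i-1}$, and
different orbits involve different cells. By Lemma~\ref{lem:simultaneous} we
can perform all of them, and we call the result $Y_i$. We have removed exactly
the $3$-cells of $Y_{i-1}$ with type in $T_i$, together with some $2$-cells
whose type is an inner edge. An inner edge lies in no triangle of $L_i$. So
(a$_i$) and (b$_i$) hold.

\smallskip
Since $L_n$ has no triangles, $Y_n$ has no $3$-cells. If $N$ has finite index,
then $M$ is finite, and so are $Y$ and $Y_n$. Theorem~\ref{the:criterion}
follows.
\end{proof}

\begin{remark}[The role of torsion]
The $3$-cell $wW_t$ of $\Sigma$ is stabilized by $wW_tw^{-1}$, which permutes
its vertices transitively. So the choice of one vertex of this cell in Step~1
cannot be made $W$-equivariantly. This is why Theorem~\ref{the:criterion} is
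compatible with the obstructions of~\cite{BLN} and~\cite{LP}.
\end{remark}

%======================================================================
\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{the:virtual}]
The implication \eqref{the:virtual:gd}~$\Rightarrow$~\eqref{the:virtual:vcd} is
clear. By Davis' computation of $H^*(W;\IZ W)$,
see~\cite[Section~8.5]{Davis}, the non-vanishing of
$\widetilde{H}^{n-1}(L;\IZ)$ implies $\vcd(W)\ge n$. For $n=3$ this gives
\eqref{the:virtual:vcd}~$\Rightarrow$~\eqref{the:virtual:H}.

Assume~\eqref{the:virtual:H}. If $U\subseteq S$ has four elements, then $W_U$
is infinite because $\dim(L)\le 2$. The group $W$ is finitely generated and
linear over $\mathbb{R}$, hence residually finite and virtually torsionfree. So
there is a torsionfree normal subgroup $N$ of finite index such that each of
these finitely many groups $W_U$ has image of order at least $f/2$ in $W/N$.

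Let $N$ be any such subgroup, and take the dismantling of
Lemma~\ref{lem:dismantlings}~\eqref{lem:dismantlings:pairs}. It has at most
$f/2$ patch steps. For $i\in I$ let $m_i$ be the order of the image of
$W_{U_i}$ in $W/N$. Every orbit of $W_{U_i}$ on $N\backslash W$ has exactly
$m_i$ elements, and $m_i\ge f/2\ge|I|$. Hence $\sum_{i\in I}1/m_i\le 1$, and
Theorem~\ref{the:criterion} provides a finite model for $BN$ of dimension at
most two. This proves~\eqref{the:virtual:gd} and the last statement of the
theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:few_sheets}]
Take the dismantling of
Lemma~\ref{lem:dismantlings}~\eqref{lem:dismantlings:single}. Then $|I|\le 8$,
and $U_i$ is a triangle of $L$ for each $i\in I$. So $W_{U_i}$ is a finite
Coxeter group of rank three, and its order is at least $8$. By (M2) every orbit
of $W_{U_i}$ on $N\backslash W$ has $|W_{U_i}|$ elements.
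Theorem~\ref{the:criterion} applies with $m_i=8$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:standard}]
The complex $L$ is acyclic, so $H^2(L;\IZ)=0$. An edge of $L$ which runs
through the interior of a pentagon of $P$ lies in exactly two triangles. Hence
the triangles of each pentagon form a patch, and $L$ has at most six sheets.
The assertions about subgroups follow from Theorem~\ref{the:few_sheets}, since
a group of finite cohomological dimension is torsionfree. The assertion about
$W_L$ is~\cite[Theorem~1.3]{LP}, applied to the representation
$\pi_1(L)\subseteq SU(2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:commutator}]
Put $N=[W_L,W_L]$. Then $W_L/N\cong(\IZ/2)^S$. Every finite subgroup of $W_L$
is conjugate into $W_U$ for a simplex $U$ of $L$ and therefore injects into
this quotient. So $N$ is torsionfree. Take the dismantling of
Lemma~\ref{lem:dismantlings}~\eqref{lem:dismantlings:sheets}. The orbits of
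$W_{U_i}$ on $N\backslash W_L$ have $2^{n_i}$ elements, and
Theorem~\ref{the:criterion} applies with $m_i=2^{n_i}$.
\end{proof}

%======================================================================
\end{document}
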